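\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Vlasov--Poisson from point charges near equilibrium]{Derivation of the Nonlinear Vlasov--Poisson System from Point Charges near Thermal Equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

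\subjclass[2020]{35Q83, 35Q70, 82C40, 82D10}
\keywords{Vlasov--Poisson, mean-field limit, Coulomb interaction, stability estimates, Landau damping}

\begin{abstract}
We study $N$ point charges on the three-dimensional torus that obey Newton's equations with the exact repulsive Coulomb force, without cut-off, noise or external field. First, we attach to a solution of the Vlasov--Poisson system an approximate solution of the $N$-particle Liouville equation, by correcting a modulated Gibbs measure for recent binary collisions. Second, we deduce a stability estimate in total variation for the law of all $N$ particles. Its error is $N^{2/15}\log N$ times the distance of the solution from thermal equilibrium. This gives the mean-field limit for independent particles sampled from a perturbation of a Maxwellian of amplitude $\delta\le N^{-2/15-\epsilon}$. The accuracy on observables is $\sqrt{\log N/N}$, which can be much smaller than $\delta^3$, so the nonlinear dynamics is resolved. For analytic perturbations the result holds up to a positive power of $N$ in time, and yields Landau damping for the particle system. The case of a fixed amplitude remains open.
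\end{abstract}

\maketitle

\section{Introduction}
\subsection{The Vlasov--Poisson system and Newton's equations}
Let $\T^3=\R^3/\mathbb Z^3$ and $\X=\T^3\times\R^3$. Points of $\T^3$ are identified with their representatives in $[-1/2,1/2)^3$. The Coulomb potential $\phi$ is the mean-zero solution of $-\Delta\phi=\delta_0-1$, and $K=-\nabla\phi$. Thus $\phi$ is even and bounded below, $\phi(x)\sim(4\pi|x|)^{-1}$ at the origin, $|K(x)|\le C|x|^{-2}$ and $|\nabla K(x)|\le C|x|^{-3}$. The motion of $N\ge3$ electrons in a neutralizing background is given by
\begin{equation}\label{N}\tag{N}
 \dot X_i=V_i,\qquad \dot V_i=\frac1{N-1}\sum_{j\ne i}K(X_i-X_j),\qquad 1\le i\le N .
\end{equation}
We write $z=(x,v)\in\X$ and $Z=(z_1,\dots,z_N)\in\X^N$. By conservation of energy, \eqref{N} defines a global smooth flow $\Phi_t$ on the set of configurations with distinct positions. This flow preserves the Lebesgue measure. For large $N$, the empirical measure $\mu_N(t)=\frac1N\sum_i\delta_{(X_i(t),V_i(t))}$ is expected to follow a probability density $f_t=f(t,\cdot)$ that solves the Vlasov--Poisson system
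\begin{equation}\label{VP}\tag{VP}
 \begin{cases}
  \partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\
  E=-\nabla U,\qquad U=\phi*\rho,\qquad \rho=\int_{\R^3}f\,dv .
 \end{cases}
\end{equation}

For smooth forces this was proved by Braun and Hepp \cite{BH} and by Dobrushin \cite{Do}, who introduced Wasserstein stability estimates for the purpose. Such estimates are now known for \eqref{VP} itself, through the work of Loeper \cite{Lo}, Holding and Miot \cite{HM}, Iacobelli \cite{Ia}, and Crippa, Inversi, Saffirio and Stefani \cite{CISS}. Our starting point is the paper of Junn\'e and Rege \cite{JR}, which treats all Wasserstein distances $W_p$, $p<\infty$, for densities in a Yudovich space. These estimates require both macroscopic densities to lie in every $L^p$ with $p<\infty$. They therefore say nothing about $\mu_N$.

The mean-field limit for singular forces has been approached by other means. In dimension three, Hauray and Jabin \cite{HJ} treated forces of size $|x|^{-\alpha}$ with $\alpha<1$, Bresch, Duerinckx and Jabin \cite{BDJ} reached $\alpha<3/2$, and Nam and Nguyen \cite{NN} recently covered the whole sub-Coulomb range $\alpha<2$. Duerinckx and Jabin \cite{DJ} derived the two-dimensional Vlasov--Poisson system.

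The three-dimensional Coulomb case is open; see \cite[Section 1.2]{NN}. The available results modify the dynamics or remove the velocity spread. Lazarovici and Pickl \cite{LP} cut the force off at distance $N^{-1/3+\epsilon}$, and Feistl-Held and Pickl \cite{FP} at distance $N^{-5/12+\epsilon}$. Bresch, Jabin and Soler \cite{BJS} and Feng and Wang \cite{FW} add Brownian noise. Duerinckx and Serfaty \cite[Appendix]{Se} consider monokinetic data.

Here we leave \eqref{N} unchanged and consider a warm plasma, at distance $\delta$ from the Maxwellian
\[
 M(v)=\Big(\frac{\beta}{2\pi}\Big)^{3/2}e^{-\beta|v|^2/2}.
\]
The inverse temperature $\beta>0$ is arbitrary and fixed throughout. When $\delta=O(N^{-1/2})$, the perturbation is a thermal fluctuation and only the linearized equation is visible. In that regime the invariance of the Gibbs measure provides a priori bounds, as exploited for smooth forces in \cite{DSR}, and we claim no novelty there. The nonlinearity of \eqref{VP} rises above the sampling noise only when $\delta\gg N^{-1/4}$. The relative entropy of the initial law with respect to equilibrium, of order $N\delta^2$, is then much larger than $\sqrt N$. This is the regime we reach.

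\subsection{Modulated Gibbs measures and assumptions}
We compare the law of the particles with the following measure.

\begin{definition}\label{def:G}
Let $f$ be a probability density on $\X$. For a kernel $k\in L^1(f\otimes f)$, set
\[
 \Pi k(z,z')=k(z,z')-\int k(z,\cdot)f-\int k(\cdot,z')f+\iint k\,f\otimes f,
\]
\[
 \cS[k](Z)=\frac1{N-1}\sum_{i\ne j}\Pi k(z_i,z_j).
\]
Regarding $\phi(x-x')$ as a kernel, define
\[
 \cF=\tfrac12\cS[\phi],\qquad G=e^{-\beta\cF}f^{\otimes N},\qquad \overline G=G\Big/\int_{\X^N}G .
\]
We call $\overline G$ the \emph{modulated Gibbs measure} of $f$. When $f=f_t$, we write $\cF_t$, $G_t$ and $\overline G_t$.
\end{definition}

For $f=M$, this is the Gibbs measure of \eqref{N}. Such measures come from the modulated free energy of Bresch, Jabin and Wang \cite{BJW}. They are used for Coulomb particles with noise in \cite{FW}.

A positive solution of \eqref{VP} is in thermal equilibrium when the function
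\[
 h=\log f+\beta\Big(\frac{|v|^2}2+U\Big)
\]
is constant on $\X$. We measure the distance from equilibrium by
\[
 A(t)=\|\nabla E(t)\|_{L^\infty}+\sup_{z\in\X}\frac{|\nabla_zh(t,z)|+|\nabla_z^2h(t,z)|}{\la v\ra},\qquad \la v\ra=\sqrt{1+|v|^2}.
\]

\begin{assumption}\label{ass}
The probability density $f\in C^2([0,T]\times\X)$ solves \eqref{VP}, the function $A$ is bounded on $[0,T]$, and $0<f(t,x,v)\le Be^{-|v|^2/B}$ for some $B>0$.
\end{assumption}

Unless stated otherwise, constants $C$ depend only on $\beta$ and $B$. In particular they do not depend on $N$ or $T$.

\subsection{Stability estimates}
Our main estimate says that the exact Coulomb flow carries the modulated Gibbs measure of $f_0$ to that of $f_t$, up to an explicit error.

\begin{theorem}\label{thm:stab}
Let $f$ satisfy Assumption \ref{ass}, and set
\[
 \eta(t)=N^{2/15}(\log N)\,A(t),\qquad \cE=\sup_{[0,T]}A+\int_0^T\big(\eta+\eta^2\big)\,dt .
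\]
\begin{enumerate}
\item For all $t\in[0,T]$,
\[
 \big\|(\Phi_t)_\#\overline G_0-\overline G_t\big\|_{L^1(\X^N)}\le C\cE .
\]
\item Suppose that $\cE\le1$, and let $\Lambda\ge2$. There is a Borel set $\Omega\subset\X^N$ with
\[
 f_0^{\otimes N}(\X^N\setminus\Omega)\le C\Lambda\cE+C(\log\Lambda)^{-2}
\]
such that, for all $t\in[0,T]$ and all Borel sets $S\subset\X^N$,
\[
 f_0^{\otimes N}\big(\{Z\in\Omega:\ \Phi_t(Z)\in S\}\big)\le C\Lambda\,\big(f_t^{\otimes N}(S)\big)^{1/3}.
\]
\end{enumerate}
\end{theorem}

Suppose that $\cE\to0$ and that the particles are initially independent with law $f_0$. By part (2), every property that holds with probability tending to one for $N$ independent samples of $f_t$ also holds, with probability tending to one, for the interacting particles at time $t$. This leads to the mean-field limit.

\begin{theorem}\label{thm:mf}
Let $\psi\in C^\infty(\X)$ be bounded with all its derivatives, with $\int\psi M=0$. Let $\delta_N\ge0$ and $1\le T_N\le N$ satisfy
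\begin{equation}\label{eq:regime}
 \delta_N\,T_N^3\,N^{2/15}\log N\longrightarrow0 .
\end{equation}
Assume that either
\begin{enumerate}
\item[(a)] the sequence $T_N$ is bounded, or
\item[(b)] $\psi$ has a bounded holomorphic extension to a strip $\{|\operatorname{Im}z|<c\}$.
\end{enumerate}
Let $f$ be the solution of \eqref{VP} with datum $f_0=(1+\delta_N\psi)M$, and let the initial data of \eqref{N} be independent with law $f_0$. Then, for every Lipschitz function $\varphi:\X\to[-1,1]$, with probability tending to one,
\begin{align}
 \sup_{t\le T_N}\Big|\int\varphi\,d\mu_N(t)-\int\varphi f_t\Big|&\le9\Big(\frac{\log N}N\Big)^{1/2},\label{eq:obs}\\
 \sup_{t\le T_N}W_1\big(\mu_N(t),f_t\big)&\le C\Big(\frac{\log N}N\Big)^{1/6},\label{eq:W1}
\end{align}
where $C$ does not depend on $N$.
\end{theorem}

Up to the logarithms, these are the errors of independent sampling. We spell out three consequences.
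\begin{itemize}
\item \emph{Nonlinear effects.} If $N^{-1/4+\epsilon}\le\delta_N\le N^{-2/15-\epsilon}$, the error in \eqref{eq:obs} is $o(\delta_N^2)$. For example, when $\psi=\cos2\pi x_1$, the term $E\cdot\nabla_v(f-M)$ creates a second harmonic of order $\delta_N^2$. The linearized equation misses this harmonic, and the particles reproduce it. If moreover $\delta_N\ge N^{-1/6+\epsilon}$, the error is $o(\delta_N^3)$.
\item \emph{Wasserstein distance.} In the latter range, the right-hand side of \eqref{eq:W1} is $o(\delta_N)$, and so is negligible compared with the perturbation.
\item \emph{Landau damping.} In case (b), the field of $f$ decays \cite{MV,BMM}. Combining \eqref{eq:obs} with \eqref{eq:LD} below, we obtain for each $k\in\mathbb Z^3\setminus\{0\}$, with probability tending to one,
\[
 \Big|\frac1N\sum_{j=1}^Ne^{-2\pi ik\cdot X_j(t)}\Big|\le C\delta_Ne^{-c\sqrt t}+C\Big(\frac{\log N}N\Big)^{1/2}\qquad\text{for all }t\le T_N .
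\]
One may take, for instance, $\delta_N=N^{-1/5}$ and $T_N=N^{1/50}$.
\end{itemize}

To our knowledge, this is the first derivation of nonlinear Vlasov--Poisson dynamics in dimension three from the unmodified equations \eqref{N}, for data that are not monokinetic. It falls short of the full mean-field conjecture, since the amplitude must tend to zero with $N$. We do not expect the exponent $2/15$ to be optimal.

\section{An $L^1$-estimate via a collision corrector}\label{sec:corr}
Throughout this section $f$ satisfies Assumption \ref{ass}. All quantities are evaluated at a given time $t$, which we omit. We write $\|\cdot\|_p$ for the norm of $L^p(f^{\otimes n})$, where $n$ is the number of variables. For a function $Y$ on $\X^N$ we set
\[
 \|Y\|_G=\int_{\X^N}|Y|\,G\,dZ .
\]
Let $\cT_n=\partial_t+\sum_{i\le n}(v_i\cdot\nabla_{x_i}+E(x_i)\cdot\nabla_{v_i})$ be the derivative along $n$ characteristics of \eqref{VP}. The derivative along the flow of \eqref{N} is
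\begin{equation}\label{eq:D}
 D=\cT_N+\sum_{i=1}^N\Xi_i\cdot\nabla_{v_i},\qquad
 \Xi_i=\frac1{N-1}\sum_{j\ne i}\big(K(x_i-x_j)-E(x_i)\big).
\end{equation}
The Liouville equation reads $DF=0$. The next proposition provides an approximate solution.

\begin{proposition}\label{prop}
There is a function $\cC\in C^1([0,T]\times\X^N)$ such that, at every time,
\[
 \|\cC\|_2\le CA,\qquad \int_{\X^N}\big|D\big((1-\cC)G\big)\big|\,dZ\le C(\eta+\eta^2).
\]
\end{proposition}

\begin{remark}
The corrector $\cC$ is a sum over the pairs of particles that have just passed each other. It is a truncated form of the pair correlation of Bogoliubov's kinetic theory, and we use it as in the perturbed test function method. The gain obtained by integrating along straight lines is that of velocity averaging lemmas. The use of cancellations in centred pair sums for the Liouville equation goes back to Jabin and Wang \cite{JW}.
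\end{remark}

The proof uses four lemmas. For $I\subset\{1,\dots,N\}$, we denote by $\cS_I[k]$ and $\cF_I$ the sums of Definition \ref{def:G} restricted to $i,j\in I$, with the same prefactor $1/(N-1)$.

\begin{lemma}\label{lem:Lp}
For $2\le p\le\infty$ and every $I$, we have $\|\cS_I[k]\|_p\le4N^{1-2/p}\|k\|_p$.
\end{lemma}
\begin{proof}
The case $p=\infty$ follows from $\|\Pi k\|_\infty\le4\|k\|_\infty$. On $L^2$, the operator $\Pi$ is an orthogonal projection. Since $\Pi k$ has mean zero in each variable, $\Pi k(z_i,z_j)$ and $\Pi k(z_l,z_m)$ are orthogonal unless $\{i,j\}=\{l,m\}$. Hence $\|\cS_I[k]\|_2^2\le\frac{2N}{N-1}\|k\|_2^2$. The Riesz--Thorin theorem gives the remaining cases.
\end{proof}

Next we bound the partition function. Uniform bounds of this kind are known; see \cite[Section 2.1]{FW} and the work of Wang and Zhao used there. We include a short proof of the version we need.

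\begin{lemma}\label{lem:Z}
For every $\gamma>0$ and every $I$,
\[
 1\le\int_{\X^N}e^{-\gamma\cF_I}f^{\otimes N}\le C(\gamma,B).
\]
\end{lemma}
\begin{proof}
Write $\E$ for the expectation under $f^{\otimes N}$. The lower bound is Jensen's inequality, since $\E\cF_I=0$.

Let $p_s$ be the heat kernel of $\T^3$, and let $\sigma\in(0,1)$ be a constant to be chosen. We have
\[
 \phi=\phi^\sharp+\phi^\flat-\sigma,\qquad\phi^\sharp=\int_0^\sigma p_s\,ds,\qquad\phi^\flat=\int_\sigma^\infty(p_s-1)\,ds,
\]
and $\Pi$ annihilates constants. The function $\phi^\flat$ is bounded and has nonnegative Fourier coefficients. With $\nu=\sum_{i\in I}(\delta_{x_i}-\rho)$, this gives
\[
 \sum_{i,j\in I}\Pi\phi^\flat(x_i,x_j)=\iint\phi^\flat(x-y)\,d\nu(x)\,d\nu(y)\ge0 .
\]
Removing the diagonal terms, we get $\cS_I[\phi^\flat]\ge-8\|\phi^\flat\|_{L^\infty}$. It remains to bound $\E\exp(-\frac\gamma2\cS_I[\phi^\sharp])$.

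We have $\phi^\sharp\ge0$, $\|\phi^\sharp\|_{L^1}=\sigma$ and $\|\phi^\sharp\|_{L^2}\le C\sigma^{1/4}$. Since $\rho\le C$, the kernel $\kappa=\Pi\phi^\sharp$ satisfies
\[
 \kappa\ge-C\sigma,\qquad\sup_y\|\kappa(\cdot,y)\|_{L^2(\rho)}\le C\sigma^{1/4}.
\]
The sum of $\kappa(x_i,x_j)$ over $i\ne j$ in $I$ is the average of $4\sum_{i\in J}\sum_{j\in I\setminus J}\kappa(x_i,x_j)$ over all subsets $J\subset I$. By convexity, it suffices to bound, uniformly in $J$,
\[
 \E\exp\Big(-\sum_{i\in J}w(x_i)\Big),\qquad w(x)=\frac{2\gamma}{N-1}\sum_{j\in I\setminus J}\kappa(x,x_j).
\]
Here $\int w\rho=0$, and $w\ge-1$ if $\sigma$ is small. We use $e^{-w}\le1-w+w^2$ and integrate the variables with index in $J$. The expectation is then at most $\E e^{Y^2}$, where $Y=\sqrt N\|w\|_{L^2(\rho)}$.

The terms of $w$ are independent and centred, so $\E Y\le(\E Y^2)^{1/2}\le C\gamma\sigma^{1/4}$. Changing one $x_j$ changes $Y$ by at most $C\gamma\sigma^{1/4}N^{-1/2}$. The bounded differences inequality gives
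\[
 \mathbb P(Y\ge\E Y+y)\le\exp\Big(-\frac{y^2}{C\gamma^2\sqrt\sigma}\Big),\qquad y\ge0 .
\]
Hence $\E e^{Y^2}\le2$ once $\sigma$ is small enough in terms of $\gamma$ and $B$.
\end{proof}

The third lemma transfers estimates from $f^{\otimes N}$ to $G$. Its last part says that the fluctuation of the force has size $N^{-1/3}$, even when two particles are held fixed.

\begin{lemma}\label{lem:G}
For $p>1$ and $m\in\{2,3\}$,
\begin{equation}\label{eq:transfer}
 \|Y\|_G\le C_p\|Y\|_p,\qquad
 \|Y\|_G\le C\int_{\X^m}\|Y(z_1,\dots,z_m,\cdot)\|_2\,f^{\otimes m}.
\end{equation}
In particular, $\|Y\|_G\le C\|Y\|_1$ if $Y$ depends on at most three particles. Moreover, for every kernel $k$,
\begin{align}
 \|\cS[k]\|_G&\le C\min\big\{\|k\|_2,\,N\|k\|_1\big\},\label{eq:S}\\
 \big\||k(z_1,z_2)|\,|\Xi_1|\big\|_G&\le CN^{-1/3}\|k\|_1+CN^{-1}\big\||x-x'|^{-2}k\big\|_1 .\label{eq:Xi}
\end{align}
\end{lemma}
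\begin{proof}
The first bound in \eqref{eq:transfer} follows from H\"older's inequality and Lemma \ref{lem:Z}. Since $\phi$ is bounded below and $|U|\le C$, we have $\Pi\phi\ge-C$. Therefore $\cF\ge\cF_I-C$ for $I=\{m+1,\dots,N\}$. The Cauchy--Schwarz inequality in the variables indexed by $I$, together with Lemma \ref{lem:Z}, gives the second bound.

Estimate \eqref{eq:S} follows from \eqref{eq:transfer}. We use Lemma \ref{lem:Lp} for the first alternative, and the triangle inequality and the symmetry of $G$ for the second.

We turn to \eqref{eq:Xi}. The term $j=2$ in $\Xi_1$ is at most $CN^{-1}|x_1-x_2|^{-2}$, which gives the last term of \eqref{eq:Xi}. For $j\ge3$, write $K=K'+K''$ with $K'=K1_{|x|\le N^{-1/3}}$, and set
\[
 \xi'(x,y)=K'(x-y)-K'*\rho(x),\qquad\xi''(x,y)=K''(x-y)-K''*\rho(x).
\]
Uniformly in $x$,
\[
 \int|\xi'(x,\cdot)|\rho\le CN^{-1/3},\qquad\int\xi''(x,\cdot)\rho=0,\qquad\int|\xi''(x,\cdot)|^2\rho\le CN^{1/3}.
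\]
Each product $|k(z_1,z_2)||\xi'(x_1,x_j)|$ depends on three particles, so its $G$-norm is at most $CN^{-1/3}\|k\|_1$. For fixed $z_1$ and $z_2$, the sum $\frac1{N-1}\sum_{j\ge3}\xi''(x_1,x_j)$ has $L^2$ norm at most $CN^{-1/2}N^{1/6}=CN^{-1/3}$. We conclude by \eqref{eq:transfer} with $m=2$.
\end{proof}

Finally, we compute the error made by $G$ in the Liouville equation. Set
\[
 a=\nabla_vh=\nabla_v\log f+\beta v,\qquad q(z,z')=a(z)\cdot K(x-x'),\qquad Q=\cS[q].
\]

\begin{lemma}\label{lem:id}
Let $k(t,z,z')$ be $C^1$, and suppose that $k$ and its first derivatives grow at most polynomially in $(v,v')$. Then
\begin{equation}\label{eq:comm}
 \cT_N\cS[k]=\cS[\cT_2k].
\end{equation}
Moreover $\cT_1a=-\nabla_xh$, and $DG=QG$ at configurations with distinct positions.
\end{lemma}
\begin{proof}
The equation $\cT_1f=0$ and an integration by parts give
\[
 \cT_1\int k(t,z,z')f(t,z')\,dz'=\int\cT_2k(t,z,z')\,f(t,z')\,dz'.
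\]
The other two averages in $\Pi k$ behave in the same way. Thus $\cT_2\Pi k=\Pi\cT_2k$, which is \eqref{eq:comm}. Since $\phi\in W^{1,1}(\T^3)$, this computation also applies to $k=\phi(x-x')$ at distinct positions.

Differentiating $\cT_1\log f=0$ in $v$ gives $\cT_1\nabla_v\log f=-\nabla_x\log f$. As $\cT_1v=-\nabla U$, we obtain $\cT_1a=-\nabla_xh$.

The kernel $\nabla_v\log f(z)\cdot K(x-x')$ has mean zero in $z$, because $\int\nabla_vf\,dv=0$. Its mean in $z'$ is $\nabla_v\log f(z)\cdot E(x)$. Hence, by \eqref{eq:D},
\[
 D\log f^{\otimes N}=\sum_i\Xi_i\cdot\nabla_v\log f(z_i)=\cS\big[\nabla_v\log f(z)\cdot K(x-x')\big].
\]
Since $\cF$ does not depend on the velocities and $K$ is odd,
\[
 D\cF=\tfrac12\cS[\cT_2\phi]=-\tfrac12\cS\big[(v-v')\cdot K(x-x')\big]=-\cS\big[v\cdot K(x-x')\big].
\]
It follows that $D\log G=D\log f^{\otimes N}-\beta D\cF=Q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
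\emph{Step 1: the corrector.} Set
\[
 \eps=\tfrac1{10}N^{-1},\qquad r=\tfrac1{10}N^{-4/15}.
\]
For a pair $(z,z')$, we write $y=x-x'$, $u=v-v'$ and $\hat u=u/|u|$. Fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We split $K=K_0+K_1+K_2$, where
\begin{align*}
 K_1(y,u)&=\big(1-\chi(|u|/\eps)\big)\big(\chi(|y|/r)-\chi(|y|/\eps)\big)K(y),\\
 K_2(y)&=\big(1-\chi(|y|/r)\big)K(y).
\end{align*}
The remainder satisfies $|K_0|\le C|y|^{-2}(1_{|y|\le2\eps}+1_{|u|\le2\eps})$. Extend $K_1(\cdot,u)$ by zero to $\R^3$, and define
\begin{align*}
 \Gamma(y,u)&=\frac1{|u|}\int_0^\infty\chi(s/r)\,K_1(y-s\hat u,u)\,ds,\\
 R(y,u)&=\frac1r\int_0^\infty\chi'(s/r)\,K_1(y-s\hat u,u)\,ds .
\end{align*}
Both functions are smooth and vanish for $|y|\ge4r$. Since $4r<1/2$, they are smooth on $\X$. An integration by parts in $s$ gives
\begin{equation}\label{eq:cell}
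 u\cdot\nabla_y\Gamma=K_1+R .
\end{equation}
We take
\[
 g(z,z')=a(z)\cdot\Gamma(x-x',v-v'),\qquad\cC=\cS[g].
\]
By Lemma \ref{lem:id},
\begin{equation}\label{eq:res}
 D\big((1-\cC)G\big)=\big(Q-D\cC-Q\,\cC\big)G .
\end{equation}

\smallskip
\emph{Step 2: bounds on the kernels.} Let $b=|y\times\hat u|\le|y|$ be the impact parameter. We have
\[
 |K_1|+|u||\nabla_uK_1|\le C(|y|+\eps)^{-2},\qquad|\nabla_yK_1|\le C(|y|+\eps)^{-3},
\]
and $\int_\R(|y-s\hat u|+\eps)^{-n}ds\le C(b+\eps)^{1-n}$ for $n=2,3$. Differentiating $\hat u$ inside $\Gamma$ produces a factor $s/|u|$, and $s\le|y|+|y-s\hat u|$. Therefore
\begin{equation}\label{eq:pt}
 |u||\Gamma|+r|R|\le C\omega_1,\qquad|u|^2|\nabla_u\Gamma|\le C\omega_2,
\end{equation}
where
\[
 \omega_1=\frac{1_{|y|\le4r}}{b+\eps}\ \le\ \omega_2=\frac{(|y|+\eps)1_{|y|\le4r}}{(b+\eps)^2}.
\]
These weights are even in $(y,u)$. Uniformly in $\hat u$, and for $p\ge2$,
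\begin{equation}\label{eq:int}
 \begin{aligned}
 \int\omega_1\,dy&\le Cr^2,&\qquad\int\omega_1^p\,dy&\le C\eps^{2-p}r\log N,\\
 \int\omega_2\,dy&\le Cr^2\log N,&\qquad\int|y|^{-2}\omega_2\,dy&\le C\log^2N .
 \end{aligned}
\end{equation}
The first three bounds follow in cylindrical coordinates around $\hat u$. For the last one, use spherical coordinates, in which $b=|y|\sin\theta$. On the support of $\omega_2$ we have $b+\eps\ge\frac12(|y|+\eps)(\sin\theta+\eps)$, so the integral is at most
\[
 C\int_0^1\frac{ds}{s+\eps}\int_0^\pi\frac{\sin\theta\,d\theta}{(\sin\theta+\eps)^2}\le C\log^2N .
\]

In all the estimates below, we bound $f$ by its Gaussian majorant, integrate first in the positions using \eqref{eq:int}, and then use
\[
 \sup_v\int_{\R^3}\frac{\la v'\ra^m}{|v-v'|^n}e^{-|v'|^2/B}\,dv'<\infty\qquad(m\ge0,\ 0\le n<3).
\]
Recall that $|a|+|\nabla_va|+|\nabla_xh|\le CA\la v\ra$. As a first application, Lemma \ref{lem:Lp} gives, for $2\le p<3$ and every $I$,
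\begin{equation}\label{eq:Cp}
 \|\cS_I[g]\|_p\le4N^{1-2/p}\|g\|_p\le C_pA\,N^{2-4/p}(r\log N)^{1/p}.
\end{equation}
The case $p=2$ proves that $\|\cC\|_2\le CA$.

\smallskip
\emph{Step 3: the term $Q-D\cC$.} Let $g^s(z,z')=g(z,z')+g(z',z)$. By \eqref{eq:D}, Lemma \ref{lem:id} and \eqref{eq:cell}, the contribution of $K_1$ cancels, and
\begin{equation}\label{eq:three}
 Q-D\cC=\cS[k_1]+\cS[k_2]-\frac1{N-1}\sum_{i\ne j}\Xi_i\cdot k_3(z_i,z_j),
\end{equation}
where
\begin{align*}
 k_1&=a(z)\cdot K_0-a(z)\cdot\big((E(x)-E(x'))\cdot\nabla_u\big)\Gamma,\\
 k_2&=a(z)\cdot(K_2-R)+\nabla_xh(z)\cdot\Gamma,\\
 k_3&=\nabla_v\Pi g^s=\nabla_vg^s(z,z')-\int\nabla_vg^s(z,\cdot)f .
\end{align*}

On the support of $\Gamma$ we have $|E(x)-E(x')|\le4rA$. Thus \eqref{eq:S}, \eqref{eq:pt} and \eqref{eq:int} give
\[
 \|\cS[k_1]\|_G\le CN\|k_1\|_1\le CN\big(A\eps+A^2r^3\log N\big)\le CA+CA^2N^{1/5}\log N .
\]
Since $\int|K_2|^2dy\le C/r$, the same estimates give
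\[
 \|\cS[k_2]\|_G\le C\|k_2\|_2\le CA\Big(\frac{\log N}r\Big)^{1/2}\le C\eta .
\]
For the last term of \eqref{eq:three}, \eqref{eq:pt} yields
\[
 |\nabla_vg^s|\le CA\la v\ra\la v'\ra\big(|u|^{-1}+|u|^{-2}\big)\omega_2,\qquad
 \int|\nabla_vg^s(z,\cdot)|f\le CA\la v\ra r^2\log N .
\]
Consequently $\|k_3\|_1\le CAr^2\log N$ and $\||y|^{-2}k_3\|_1\le CA\log^2N$. By symmetry and \eqref{eq:Xi}, the $G$-norm of the last term of \eqref{eq:three} is at most
\[
 N\big\||k_3(z_1,z_2)|\,|\Xi_1|\big\|_G\le CA\big(N^{2/3}r^2\log N+\log^2N\big)\le C\eta .
\]
Altogether,
\begin{equation}\label{eq:lin}
 \|Q-D\cC\|_G\le C(\eta+\eta^2).
\end{equation}

\smallskip
\emph{Step 4: the term $Q\,\cC$.} Let $\ell=N^{-2/3}$, $q'=q1_{|y|\le\ell}$ and $q''=q-q'$. Lemma \ref{lem:Lp} gives $\|\cS[q'']\|_2\le CA\ell^{-1/2}=CAN^{1/3}$. As $p\downarrow2$, the power of $N$ on the right of \eqref{eq:Cp} tends to $-2/15$. We can therefore fix $p\in(2,3)$ such that $\|\cC\|_p\le CAN^{-1/15}$. Since $\frac12+\frac1p<1$, H\"older's inequality and \eqref{eq:transfer} give
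\[
 \|\cS[q'']\,\cC\|_G\le CA^2N^{4/15}.
\]

By symmetry, $\|\cS[q']\,\cC\|_G\le N\|\Pi q'(z_1,z_2)\,\cC\|_G$. We decompose
\[
 \cC=\cS_{\{3,\dots,N\}}[g]+\frac1{N-1}\sum_{j\ge3}\big(\Pi g^s(z_1,z_j)+\Pi g^s(z_2,z_j)\big)+\frac{\Pi g^s(z_1,z_2)}{N-1},
\]
and use the pointwise bounds
\[
 |\Pi q'|\le CA\la v\ra\big(|y|^{-2}1_{|y|\le\ell}+\ell\big),\qquad
 |\Pi g^s|\le CA\la v\ra\la v'\ra\big(|u|^{-1}\omega_1+r^2\big).
\]
For the first piece of $\cC$, we apply \eqref{eq:transfer} with $m=2$ and \eqref{eq:Cp} with $p=2$. The products arising from the other two pieces depend on at most three particles, so it suffices to integrate them against $f^{\otimes3}$. In the second piece we integrate $z_j$ first. In the third we use $\omega_1\le\omega_2$ and the last bound of \eqref{eq:int}. In this order, the three contributions give
\[
 \|\cS[q']\,\cC\|_G\le CA^2\big(N\ell\sqrt{r\log N}+N\ell r^2+\log^2N\big)\le CA^2N^{4/15}.
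\]
Hence $\|Q\,\cC\|_G\le C\eta^2$. Together with \eqref{eq:res} and \eqref{eq:lin}, this proves the proposition.
\end{proof}

\section{Stability estimates for the Liouville equation}
\subsection{Why the modulated Gibbs measure needs a correction}
For a square integrable force, the identity $DG=QG$ and \eqref{eq:S} would give $\int|DG|\le CA$. The Coulomb force is not square integrable. If we split it at a distance $\ell$ and use both alternatives in \eqref{eq:S}, we only get
\[
 \int|DG|\le CA\big(N\ell+\ell^{-1/2}\big),
\]
and the best choice $\ell=N^{-2/3}$ gives $CAN^{1/3}$. This would restrict us to $\delta\ll N^{-1/3}$. Then $\delta^2\ll N^{-1/2}$, and \eqref{VP} cannot be distinguished from its linearization.

This bound is wasteful, because $Q$ is large only during close encounters, and these are brief. The corrector replaces the force of an encounter by its average $R$ along a segment of length $r$. The $L^2$ norm of $R$ is about $r^{-1/2}$, with only a logarithmic loss from the impact parameters down to $1/N$. The price is that the other particles deflect the pair while it travels along the segment. By \eqref{eq:Xi}, this costs about $N^{2/3}r^2$. The two errors balance at $r\simeq N^{-4/15}$, where both are of order $N^{2/15}$. At no point do we compare two trajectories of \eqref{N}.

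\subsection{Proof of the main estimate}
\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $\widetilde G=(1-\cC)G$, and define
\[
 \mathcal R(Z)=|\cC_0(Z)|\,G_0(Z)+\int_0^T|D\widetilde G|\big(s,\Phi_s(Z)\big)\,ds .
\]
The function $\widetilde G$ is $C^1$ along every trajectory that starts from distinct positions. Hence, for every such $Z$ and all $t\in[0,T]$,
\begin{equation}\label{eq:path}
 \big|\widetilde G_t(\Phi_t(Z))-G_0(Z)\big|\le\mathcal R(Z).
\end{equation}
Since $\Phi_s$ preserves the Lebesgue measure, Proposition \ref{prop} and \eqref{eq:transfer} give
\begin{equation}\label{eq:Rint}
 \int_{\X^N}\mathcal R\,dZ\le C\cE,\qquad\int_{\X^N}|\widetilde G_t-G_t|\,dZ\le CA(t).
\end{equation}
It follows that $\|G_t\circ\Phi_t-G_0\|_{L^1}\le C\cE$. In particular, the masses of $G_t$ and $G_0$ differ by at most $C\cE$. Both masses are at least $1$ by Lemma \ref{lem:Z}, so dividing by them proves (1).

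For (2), let $\Omega$ be the set of configurations with distinct positions such that
\[
 e^{\beta\cF_0}\le\Lambda\qquad\text{and}\qquad\mathcal R\le\tfrac12G_0 .
\]
As $\phi\in L^2(\T^3)$, Lemma \ref{lem:Lp} gives $\|\cF_0\|_2\le C$. By Chebyshev's inequality, the first condition fails with $f_0^{\otimes N}$-probability at most $C(\log\Lambda)^{-2}$. Where it holds, we have $f_0^{\otimes N}\le\Lambda G_0$. By \eqref{eq:Rint}, the probability that the first condition holds and the second fails is therefore at most
\[
 \Lambda\int_{\{G_0<2\mathcal R\}}G_0\,dZ\le C\Lambda\cE .
\]

On $\Omega$, \eqref{eq:path} gives $f_0^{\otimes N}\le\Lambda G_0\le2\Lambda\,\widetilde G_t\circ\Phi_t$ for all $t\in[0,T]$. We change variables and apply H\"older's inequality with respect to $f_t^{\otimes N}$:
\[
 f_0^{\otimes N}\big(\Omega\cap\Phi_t^{-1}(S)\big)\le2\Lambda\int_S|\widetilde G_t|\,dZ
 \le2\Lambda\,\|1-\cC_t\|_2\,\|e^{-\beta\cF_t}\|_6\,\|1_S\|_3 .
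\]
The first norm is bounded by Proposition \ref{prop}, because $A\le\cE\le1$. The second is bounded by Lemma \ref{lem:Z}. This proves (2).
\end{proof}

\section{Perturbations of a Maxwellian}
To prove Theorem \ref{thm:mf}, we estimate $A(t)$ for the solution with datum $(1+\delta\psi)M$. In this section, constants may also depend on $\psi$ and, in case (a), on $\sup_NT_N$. They do not depend on $N$ or $\delta$.

We first recall why, for small $\delta$, there is a smooth solution on $[0,T_N]$ with
\begin{equation}\label{eq:E}
 \|E(t)\|_{C^2}\le C\delta\la t\ra^{-5}.
\end{equation}
In case (a), this is the classical Sobolev theory. The norm $n(t)=\|\la v\ra^2(f_t-M)\|_{H^4(\X)}$ controls $\|E(t)\|_{H^5}$, and the usual energy estimate gives $\dot n\le C(n+n^2)$. Since $n(0)\le C\delta$, we have $n\le C\delta$ on any given bounded interval when $\delta$ is small.

In case (b), we use nonlinear Landau damping \cite{MV}, in the form of \cite[Theorem 1]{BMM} with Gevrey exponent $1/2$. For the repulsive Coulomb interaction, the Maxwellian satisfies the Penrose stability condition. The Fourier transforms of the functions $v^\alpha\psi M$ decay exponentially, so the Gevrey norms of the perturbation are $O(\delta)$. The theorem then provides $\delta_*,c,C>0$ such that, for $\delta\le\delta_*$, the solution is global and smooth, and
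\begin{equation}\label{eq:LD}
 |\widehat\rho(t,k)|\le C\delta\exp\big(-c\sqrt{|k|(1+t)}\big),\qquad k\in\mathbb Z^3\setminus\{0\},\quad t\ge0 .
\end{equation}
This implies \eqref{eq:E}.

\begin{lemma}\label{lem:A}
For small $\delta$, the solution satisfies Assumption \ref{ass} on $[0,T_N]$, with $B$ independent of $\delta$ and $N$. Moreover $A(t)\le C\delta\la t\ra^2$.
\end{lemma}
\begin{proof}
By \eqref{eq:E}, the velocity changes by at most $C\delta$ along a characteristic of \eqref{VP}. Since $0<f_0\le2M$, this gives positivity and the Gaussian bound.

Set $w(t,x,v)=\log(f/M)(t,x+tv,v)$ and $\widetilde E(t,x,v)=E(t,x+tv)$. Then
\[
 \partial_tw+\widetilde E\cdot(\nabla_v-t\nabla_x)w=\beta v\cdot\widetilde E,\qquad w(0)=\log(1+\delta\psi).
\]
By \eqref{eq:E}, the vector field $(-t\widetilde E,\widetilde E)$ has $C^2$ norm at most $C\delta\la t\ra^{-2}$, which is integrable in time. Its flow between any two times therefore moves points by at most $C\delta$, and has uniformly bounded first and second derivatives. The source term and its first two derivatives in $z$ are bounded by $C\delta\la v\ra\la t\ra^{-3}$, and $\|w(0)\|_{C^2}\le C\delta$. Duhamel's formula gives
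\[
 |\nabla_zw|+|\nabla_z^2w|\le C\delta\la v\ra .
\]
Up to an additive constant, $h(t,x,v)=w(t,x-tv,v)+\beta U(t,x)$. The bound on $A$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mf}]
Let $\theta_N$ be the quantity in \eqref{eq:regime}. By Lemma \ref{lem:A}, Theorem \ref{thm:stab} applies on $[0,T_N]$ for large $N$, with $\cE\le C(\theta_N+\theta_N^2)\to0$. Choose $\Lambda=\min\{\cE^{-1/2},N\}$. The corresponding set $\Omega$ has probability tending to one.

For $t\le T_N$, let $S_t$ be the set of configurations whose empirical measure $\mu$ satisfies
\[
 \Big|\int\varphi\,d\mu-\int\varphi f_t\Big|>8\Big(\frac{\log N}N\Big)^{1/2}
 \qquad\text{or}\qquad
 W_1(\mu,f_t)>C_1\Big(\frac{\log N}N\Big)^{1/6}.
\]
Under $f_t^{\otimes N}$, the first event has probability at most $2N^{-32}$ by Hoeffding's inequality. For the second we use \cite[Theorem 2]{FG}: for $N$ independent samples of a law on $\R^6$ with a finite Gaussian moment, the $W_1$ distance between the empirical measure and the law exceeds $s\in(0,1]$ with probability at most $Ce^{-cNs^6}$. The constants depend only on that moment. We apply this with $\T^3$ viewed as a cube, which can only increase distances. For $C_1$ large enough, we obtain $f_t^{\otimes N}(S_t)\le CN^{-30}$, uniformly in $t$.

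The grid $[0,T_N]\cap N^{-7}\mathbb Z$ has at most $N^8+1$ points. By Theorem \ref{thm:stab}(2), the probability that $Z\in\Omega$ and $\Phi_t(Z)\in S_t$ at some grid time $t$ is at most $CN^8\Lambda N^{-10}\le C/N$.

It remains to pass from the grid to all times. The energy
\[
 H=\frac12\sum_i|V_i|^2+\frac1{2(N-1)}\sum_{i\ne j}\big(\phi(X_i-X_j)-\min\phi\big)
\]
is conserved and is a sum of nonnegative terms. Its expectation is at most $CN$, so $H\le N^2$ outside an event of probability at most $C/N$. When $H\le N^2$, we have $|V_i|\le2N$ and $|X_i-X_j|\ge cN^{-3}$ at all times, and hence $|\dot V_i|\le CN^6$. Therefore
\[
 W_1\big(\mu_N(t),\mu_N(s)\big)\le CN^6|t-s| .
\]
We also have $W_1(f_t,f_s)\le C|t-s|$, because $E$ and the first velocity moment of $f$ are bounded. Between consecutive grid times, the quantities in \eqref{eq:obs} and \eqref{eq:W1} thus vary by $O(1/N)$. This proves both estimates.
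\end{proof}

\end{document}
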